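\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}\def\A{{\mathbb A}}\def\P{{\mathbb P}}
\def\O{{\mathcal O}}\def\EE{{\mathcal E}}\def\X{{\mathcal X}}\def\V{{\mathcal V}}
\def\cB{{\mathcal B}}\def\cR{{\mathcal R}}\def\cS{{\mathcal S}}\def\cC{{\mathcal C}}
\def\Sel{{\rm Sel}}\def\PGL{{\rm PGL}}\def\Sp{{\rm Sp}}\def\Cl{{\rm Cl}}
\def\ind{{\rm ind}}\def\reg{{\rm reg}}\def\Stab{{\rm Stab}}
\def\bL{\overline{\Lambda}}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{Secondary terms in the first two moments of $|\Sel_2(E)|$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

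\begin{abstract}
We find a secondary term of order $X^{3/4}$ in the second moment of $|\Sel_2(E)|$, for a positive density family of elliptic curves counted with a smooth weight at height $X$. It is exactly $15$ times the secondary term in the first moment. This result is unconditional over global function fields with large constant field. Over $\Q$ it assumes a bound on the $2$-torsion in class groups of cubic fields. We also obtain the secondary term in the smoothed first moment, unconditionally, over every global field of characteristic not $2$ or $3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Poonen and Rains \cite{PR} conjectured a distribution for the $2$-Selmer groups of elliptic curves, under which $|\Sel_2(E)|$ has moments $3,15,135,\dots$. The first moment was established over $\Q$ by Bhargava and Shankar \cite{BS}, and over global fields by Bhargava, Shankar and Wang \cite{BSW2}. Bhargava, Shankar and Swaminathan \cite{BSS} showed that the second moment over $\Q$ is at most $15$. The tables of \cite{data} are visibly far from the limit, and Shankar and Taniguchi \cite{ST} proved that the first moment over $\Q$ has an expansion with terms of orders $X^{5/6}$ and $X^{3/4}$. One would like to know how the whole distribution differs from its limit at this scale. For that, one moment is not enough. In this paper we treat the second.

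Let $k$ be a global field of characteristic not $2$ or $3$. Let $S$ be a finite nonempty set of places such that $\O_S$ is a principal ideal domain. If $k$ is a number field, assume that $S$ contains the infinite places and those dividing $6\,{\rm Disc}(k)$. For $A,B\in\O_S$ with $\Delta:=-4A^3-27B^2\neq0$, let $E_{AB}$ be the curve $y^2=x^3+Ax+B$. Let $\EE$ be the set of these equations that are minimal outside $S$. Let $\EE^\reg\subset\EE$ be the subset, of positive density, for which $\O_S[x]/(x^3+Ax+B)$ is integrally closed.

For each $v\in S$, fix a smooth compactly supported function $W_v$ on $k_v^2\setminus\{\Delta=0\}$, and put $W=\prod_{v\in S}W_v$. For $\tau\in k_S^\times$ and $\mathcal F\in\{\EE,\EE^\reg\}$, set
\[
X:=|\tau|^{12},\qquad M_j(\mathcal F,\tau):=\sum_{E_{AB}\in\mathcal F}W(\tau^{-4}A,\tau^{-6}B)\,|\Sel_2(E_{AB})|^j .
\]
This is a sum over curves of height about $X$. Write $\V$ for the integral over $\A^2$ of $W$ times the characteristic function of the local conditions defining $\mathcal F$, so that $M_0=(\V+o(1))X^{5/6}$. Consider the hypothesis
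\begin{equation}\label{hyp}
|\Cl(K)[2]|\ll N({\rm Disc}(K/k))^{1/12000}\quad\mbox{for all cubic extensions }K/k.
\end{equation}
It is true for function fields with at least $2^{12000}$ constants, because $|\Cl(K)[2]|\leq2^{2g_K}$.

\begin{Theorem}\label{T1}
Let $k$ be $\Q$ or a global function field of characteristic at least $5$, and suppose that \eqref{hyp} holds. Then there is a constant $C=C(W)$ such that
\begin{align*}
M_1(\EE^\reg,\tau)&=3\,\V X^{5/6}+C\,X^{3/4}+O_\epsilon(X^{3/4-1/84+\epsilon}),\\
M_2(\EE^\reg,\tau)&=15\,\V X^{5/6}+15\,C\,X^{3/4}+O_\epsilon(X^{3/4-1/12000+\epsilon}).
\end{align*}
\end{Theorem}

Over $\Q$, the bound \eqref{hyp} is a case of the standard conjecture on torsion in class groups, and it is open: the exponent proved in \cite{BSTTTZ} is $0.2784\ldots$. We use it only in the tail estimate of Corollary \ref{cor:tail}, and we have not been able to remove it. We also do not treat the second moment over all of $\EE$, or with a sharp archimedean cutoff. The first moment needs no hypothesis.

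\begin{Theorem}\label{T2}
Let $k$ be any global field of characteristic not $2$ or $3$, and let $\mathcal F\in\{\EE,\EE^\reg\}$. Then
\[
M_1(\mathcal F,\tau)=3\,\V X^{5/6}+C(\mathcal F,W)X^{3/4}+O_\epsilon(X^{3/4-1/84+\epsilon}).
\]
There exist $S$ and $W\geq0$ for which $C(\EE^\reg,W)$ is a positive multiple of $\zeta_k(1/2)$.
\end{Theorem}

In particular, the secondary terms in Theorem \ref{T1} do not vanish identically over $\Q$ or over $\F_q(t)$. For $k=\Q$, the expansion in Theorem \ref{T2} is a smoothed form of the main result of \cite{ST}.

The factor $15$ in the secondary term suggests a second order form of the Poonen--Rains heuristics. Let $p_r$ be their probability that $\dim\Sel_2(E)=r$, and put $\varepsilon=CX^{-1/12}/\V$. We conjecture that at height $X$ the moments of $|\Sel_2(E)|$ agree, up to $o(X^{-1/12})$, with those of
\[
p_r\Bigl(1+\varepsilon\,\frac{2^r-3}{6}\Bigr).
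\]
The first two of these are $3+\varepsilon$ and $15+15\varepsilon$, as in Theorem \ref{T1}.

\subsubsection*{Outline of the proofs}

Following \cite{ST}, we expand the weight that detects Selmer elements into periodic functions supported on sparse sets, and bound the tail of the expansion by fibering over fields. For binary quartic forms, we evaluate each term by Poisson summation, in the spirit of Shintani \cite{Shin} and Yukie \cite{Yu}. Only nilpotent frequencies survive, and they give an essentially exact formula.

For the second moment, we parametrize pairs of Selmer elements by Lagrangian subspaces of Bhargava's space of $2\times2\times2$ cubes \cite{Bh}. In an affine chart this is the parametrization of \cite{BSS}, which rests on work of Wood \cite{Wo}. The Lagrangian form has two advantages. It is symmetric in $\sigma_1$, $\sigma_2$ and $\sigma_1+\sigma_2$, so it shows three cusps, each contributing to the secondary term. And it turns the count into a Siegel Eisenstein series on $\Sp_8$.

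The sieve must be carried past moduli of size $X^{1/12}$, where a general congruence condition is too expensive. We show that the dominant part of the sieve weight lies in small representations of $\Sp_8(\F_q)$. On these, the functional equation has a small conductor.

The parametrizations are in \S\ref{sec:param}, and the formula for quartic forms is in \S\ref{sec:quartic}. We decompose the local weights in \S\ref{sec:local} and study the Eisenstein series in \S\ref{sec:eis}. The tail estimates are in \S\ref{sec:unif}, and \S\ref{sec:proofs} completes the proofs.

\section{Parametrization results}\label{sec:param}

Throughout, $p$ is a prime of $\O_S$, of norm $q\geq5$, and a bar denotes reduction modulo $p$. We write $\cC=\A^\times/k^\times$. The letter $\lambda$ denotes an element of $k_S^\times$, and $T=|\lambda|$. In the end $\lambda=\tau^2$ and $T=X^{1/6}$. Implied constants may depend on $k$, $\epsilon$ and the data at $S$. Divisor functions, and products of one bounded factor for each prime of a modulus, are absorbed into $T^\epsilon$.

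\subsection{Binary quartic forms}

Let $G_1=\PGL_2$ act on the space $V$ of binary quartic forms $f=(a,b,c,d,e)$, with the usual twist by $\det^{-2}$. The resolvent of $f$ is
\begin{equation}\label{res}
x^3+cx^2+(bd-4ae)x+(ad^2+b^2e-4ace).
\end{equation}
Translating it to $x^3+Ax+B$ defines the invariants $A,B,\Delta$ of $f$. We write $\ind$ for the index of the ring defined by this cubic in its integral closure, and also for the norm of this index. The form $\kappa_{AB}=(0,1,0,A,B)$ has invariants $(A,B)$. The following is classical; see \cite{BSD,BS,CFS,BSW2}.

\begin{theorem}\label{th:quartic}
Let $F$ be $k$ or a completion of $k$, and let $E=E_{AB}$ be an elliptic curve over $F$. The stabilizer of a form with invariants $(A,B)$ is $E[2]$. The $G_1(F)$-orbits of such forms correspond to the kernel of $H^1(F,E[2])\to H^1(F,G_1)$, and the zero class consists of the forms with a root. The soluble orbits correspond to $E(F)/2E(F)$, and for $F=k$ the locally soluble orbits correspond to $\Sel_2(E)$. Over $k_p$, a soluble orbit with integral invariants contains an integral form.
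\end{theorem}

\subsection{Pairs of Selmer elements}

The determinant on $k^2$ induces a symmetric form $(\,,)$ on $Q=k^2\otimes k^2$, and a symplectic form $\langle\,,\rangle$ on $k^8=k^2\otimes k^2\otimes k^2$. Write $e_{ijl}=e_i\otimes e_j\otimes e_l$. Let $\X\subset\wedge^4k^8$ be the variety of nonzero Pl\"ucker vectors $w$ of Lagrangian subspaces $\Lambda$. The group $G_2=\PGL_2^3$ acts on $\X$, with each factor twisted by $\det^{-2}$.

For $u\in\P^1$, let $\Lambda_i(u)$ be the Lagrangian of tensors whose $i$-th factor is $u$. Its Pl\"ucker vector is quartic in $u$, and wedging it with $w$ defines a binary quartic form $f_i(w)$. We choose signs compatibly with cyclic permutation of the factors. If $a=f_1(w)(e_0)\neq0$, then
\begin{equation}\label{chart}
\Lambda=\{e_0\otimes Ry+e_1\otimes y:y\in Q\},\qquad f_1(w)(xe_0+e_1)=a\det(x-R),
\end{equation}
for a self-adjoint operator $R$ on $Q$. The form $dw=a^4\,da\,dR$ is $\Sp_8$-invariant.

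\begin{theorem}\label{th:pairs}
The three forms $f_i(w)$ have the same invariants. For $F$ and $E$ as above, their classes give a bijection between $G_2(F)$-orbits on $\X(F)$ with invariants $(A,B)$ and triples $(\sigma_1,\sigma_2,\sigma_3)$ in the kernel of Theorem \ref{th:quartic} with $\sigma_1+\sigma_2+\sigma_3=0$. The stabilizer is $E[2]^2$.
\end{theorem}

\begin{proof}
Let $E_0,\dots,E_3$ be $e_{000},e_{011},e_{101},e_{110}$, and let $E_j'$ be the basis vector with complementary indices. Consider the multiples of $\bigwedge_j(E_j+t_jE_j')$. Their translates under $G_2$ are dense, since at $t_j=0$ the six root subgroups supply the six remaining tangent directions. Up to a common scalar, these vectors have
\[
f_i=(x^2-t_0t_iy^2)(y^2-t_jt_lx^2),\qquad\{i,j,l\}=\{1,2,3\}.
\]
The resolvent depends only on $t_0t_1t_2t_3$, which proves the first claim.

Suppose $\Delta\neq0$, and work over a separable closure. We may move $f_1$ to a fixed form with $a\neq0$. Then $R$ has distinct eigenvalues and an orthonormal eigenbasis. So all such $R$ are conjugate under ${\rm PSO}(Q)=\PGL_2^2$, with stabilizer of order $4$. Hence there is one geometric orbit, and its stabilizer $\Sigma\subset E[2]^3$ has order $16$.

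A nontrivial element $(1,1,\gamma)\in\Sigma$ would give a nonzero skew-adjoint operator commuting with $R$. This is impossible, since the commutant of $R$ consists of polynomials in $R$. By symmetry, $\Sigma$ projects isomorphically onto each pair of factors. For generic $(A,B)$ the Galois module $E[2]$ has no nontrivial automorphism, so $\Sigma$ is the subgroup of sum zero. This persists under specialization.

It remains to find a rational $w_0$ whose three classes vanish. Identify $k^8$ with the polynomials of degree at most $1$ in each of $x_1,x_2,x_3$. The vectors
\[
x_1-x_2,\quad x_2-x_3,\quad x_1x_2+x_1x_3+x_2x_3+A,\quad x_1x_2x_3-Ax_1-2B
\]
span a Lagrangian. For each $i$ it contains a nonzero polynomial free of $x_i$, so each $f_i$ has a root. Setting $x_1=x$ and taking the determinant gives $\pm2(x^3+Ax+B)$. So we may take $w_0$ to be $\pm\frac12$ times the wedge product. The rational orbits then correspond to the kernel of $H^1(F,\Sigma)\to H^1(F,G_2)$.
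\end{proof}

Triples of quartics of sum zero also appear in Fisher's formula for the Cassels--Tate pairing \cite{Fi}. The equality of invariants parallels a known property of the minimal nilpotent orbit of $E_6$ \cite{MT}.

\subsection{Measures}

Let $(G,\mathcal Y)$ be $(G_1,V)$ or $(G_2,\X)$. All adelic measures are Tamagawa measures, so $[G]:=G(k)\backslash G(\A)$ has volume $2$ or $8$. We give $G(\O_p)$ volume $1$, and write $O_\phi(w)=\int_G\phi(g^{-1}w)\,dg$. On $\Delta\neq0$, the gauge form of $\mathcal Y$ is a constant multiple of $dg\,dA\,dB$, since the ratio is an invariant unit of degree $0$. Hence
\begin{equation}\label{jac}
\int\phi_v=c_v\int\sum_{\text{orbits }w\text{ over }(A,B)}\frac{O_{\phi_v}(w)}{|\Stab(w)(k_v)|}\,dA\,dB,\qquad\prod_vc_v=1.
\end{equation}

Let $W_p$ be the characteristic function of the condition defining $\mathcal F$ at $p$. We say that $\phi_v$ {\it matches} $W_v$ if $O_{\phi_v}$ equals $W_v(A,B)$ on the orbits whose classes are soluble, and vanishes on the others. For $v\in S$, a partition of unity gives a matching smooth function with compact support in $\{\Delta\neq0\}$. We fix one, and average it over a maximal compact subgroup. Since $|E(k_v)/2E(k_v)|=|2|_v^{-1}|E(k_v)[2]|$, matching at every place gives $\prod_v\int\phi_v=\V$.

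A {\it test function of modulus $n$} is a product $\phi=\bigotimes\phi_v$, invariant under the standard maximal compact subgroup of $G(\A)$, of the following kind. Its components at $S$ are fixed smooth functions with compact support in $\{\Delta\neq0\}$. For $p\nmid n$, the function $\phi_p$ is the characteristic function $\mathbf 1$ of the integral forms, or of the primitive integral $w$. For $p\mid n$, it is locally constant and supported on that set. Here $n$ is squarefree. Put
\[
N(\phi;g,\lambda)=\sum_{w\in\mathcal Y(k)}\phi(g^{-1}w/\lambda).
\]

In Iwasawa coordinates on $G_1(\A)$, the Haar measure involves $|t|^{-1}dt$, for an idele $t$ such that $g^{-1}$ multiplies the coefficient $a$ by $t^2$. Each point of $[G_1]$ has a representative in a Siegel set with $y:=|t|\gg1$ maximal. Then $\|g^{-1}e_0\|=y^{-1/2}$, and the set where $y\geq Y$ has measure $O(1/Y)$. On $[G_2]$ there are three such coordinates $y_i$, and we write $y=y_1y_2y_3$.

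\section{Secondary terms in a smoothed count of binary quartic forms}\label{sec:quartic}

For a test function $\phi$ on $V$ or $\X$, let $P(a)\,da$ be the image of the measure $\phi\,dw$ under the leading coefficient $a$ of $f$ or $f_1$. For an idele $t$, set
\[
D_\phi(t)=|t|\sum_{a\in k^\times}P(at)-\int\phi,\qquad
\cS(\phi)=\int_\cC D_\phi(t^2)|t|^{-1}dt,\qquad
\|\phi_p\|=\int|\phi_p|\,|\Delta|_p^{-1/5}.
\]
Note that $D_\phi(t)=-\int\phi$ once $|t|$ is larger than a constant.

\begin{lemma}\label{lem:D}
We have $D_\phi(t)\ll|t|^{3/5}(Nn)^{3/10+\epsilon}\prod_{p\mid n}\|\phi_p\|$. The exponent $3/10$ may be replaced by $0$ if every $\phi_p$ is invariant under scaling by $\O_p^\times$.
\end{lemma}

\begin{proof}
Consider the Tate integral $Z(\chi)=\int P(a)\chi(a)\,d^\times a$, for quasi-characters $\chi$ of $\cC$. For $p\nmid n$ and $\chi_p=|\cdot|^s$, its local factor is $\zeta_p(s)$ in the case of $V$. In the case of $\X$ it is the Siegel series of the zero matrix \cite{Shim},
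\[
\frac{\zeta_p(s)\zeta_p(2s+1)\zeta_p(2s+3)}{\zeta_p(s+4)\zeta_p(2s+4)\zeta_p(2s+6)}.
\]
The factors at $S$ are holomorphic for $\Re\chi>0$ and decay rapidly. The torus of $G(\O_p)$ shows that $Z(\chi)=0$ unless $\chi_p^2$ is unramified. So the conductor of $\chi$ outside $S$ divides $n$, and it is trivial in the scaling invariant case.

Apply Mellin inversion and move to $\Re\chi=2/5$. The pole at $|\cdot|$ gives $\int\phi$. By the convexity bound for $L(\chi)$ and the invariance of $\phi_p$, it remains to show for integral $f$ that
\[
\int_{\P^1(k_p)}|f(u)|^{-3/5}du\ll|\Delta|^{-1/5}.
\]
The points $u$ at distance $r$ from the nearest root have measure $O(r)$. For such $u$, the value $|f(u)|$ is the supremum of $|f|$ on the disc of radius $r$ about that root. Rescaling this disc gives $|f(u)|\geq r^2|\Delta|^{1/6}$, so these points contribute $O(r^{-1/5}|\Delta|^{-1/10})$. The roots are at least $|\Delta|^{1/2}$ apart, and below that radius the contributions decay geometrically. Summing over $r$ proves the bound.
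\end{proof}

Identify $V$ with its dual by an invariant pairing. We say that $\phi_p$ has {\it conductor at most $\mathfrak c_p$} if $|A(\xi)|_p\leq\mathfrak c_p^2$ and $|B(\xi)|_p\leq\mathfrak c_p^3$ on the support of $\widehat{\phi_p}$. A function that is periodic modulo $p^j$ has conductor at most $q^j$.

\begin{proposition}\label{prop:trace}
Let $\phi$ be a test function on $V$ with $\prod_p\mathfrak c_p\leq T^{1-\epsilon}$, whose period and supremum are $T^{O(1)}$. Then, with error $O(T^{-100})$,
\[
\int_{[G_1]}N(\phi;g,\lambda)\,dg=T^5\Bigl(2\int\phi+\int_{\A^2}O_\phi(\kappa_{AB})\,dA\,dB+\int_\cC D_\phi(t^2/\lambda)|t|^{-1}dt\Bigr).
\]
If $\lambda$ is a square, the last term contributes $\cS(\phi)T^{9/2}$.
\end{proposition}

\begin{proof}
Let $Y$ be a large power of $T$. For $y>Y$, a form counted by $N$ would have $a=b=0$ and hence $\Delta=0$. So we may restrict the integral to $y\leq Y$. Poisson summation gives $N=T^5\sum_\xi\widehat\phi(\lambda g^{-1}\xi)$. If $A(\xi)$ or $B(\xi)$ is nonzero, then by the product formula and the bound on the conductor, either the term vanishes or $\lambda g^{-1}\xi$ has size $\gg T^{\epsilon}$ at the infinite places. These terms are therefore negligible. The term $\xi=0$ gives $2T^5\int\phi$.

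Every other $\xi$ has a unique rational root of multiplicity at least $3$. We unfold to the Borel subgroup, keeping the nonzero $\xi$ that are dual to the coefficients $a$ and $b$. The resulting integrand is negligible for $|t|<1/Y$, so the truncation may be replaced by $|t|\leq Y$.

Let $P_2(b)=\int\phi(0,b,c,d,e)\,dc\,dd\,de$, and note that $P_2(0)=0$. Average over the unipotent radical and apply Poisson summation in one variable. The $\xi$ dual to $a$ alone give
\[
T^4|t|^2\sum_{a\in k}P(at^2/\lambda)-T^5\int\phi .
\]
For the other $\xi$, the averaging turns the sum over the frequency dual to $a$ into an integral, and they give
\[
T^3|t|^3\sum_{b\in k^\times}P_2(bt/\lambda)-T^4|t|^2P(0).
\]
The two terms containing $P(0)$ cancel. Integrating against $|t|^{-1}dt$ leaves the last term of the proposition, together with $T^5\int_{\A^\times}P_2(t)|t|^2dt$. The forms with $a=0$ and $b\neq0$ are uniquely the translates of the $\kappa_{AB}$ by the Borel subgroup. This change of variables turns the latter integral into $\int O_\phi(\kappa_{AB})\,dA\,dB$.
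\end{proof}

\section{Decomposing the local weights}\label{sec:local}

The {\it type} of $(A,B)$ at $p$ is the pair $(\ell,m)$, where $\ell$ is maximal with $p^{2\ell}\mid A$ and $p^{3\ell}\mid B$, and $v(\Delta)=6\ell+m$. The set of $(A,B)$ of this type has measure $O(q^{-5\ell-m})$. We say that a function has {\it level $j$} if it is supported where $p\mid\ind$ and $p^{j+1}\mid\Delta$. For $j\geq2$, the second condition implies the first.

\subsection{Weights on binary quartic forms}

For an integral form $f$, let $\mu(f)=O_{\mathbf1}(f)$. This is the number of vertices of the tree of $\PGL_2(k_p)$ at which $f$ is integral, and these vertices form a subtree. Let $\nu(f)$ be the number of them adjacent to the base vertex. An integral neighbor corresponds to a basis in which $f=(a,b,c,pd,p^2e)$, and the form at that neighbor is $(p^2a,pb,c,d,e)$. We say that $f$ has {\it square type} if $\bar f$ is a constant times a square.

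\begin{lemma}\label{lem:quartic}
Let $f$ be integral with $\Delta\neq0$.
\begin{itemize}
\item[{\rm (a)}] We have $p\mid\ind$ if and only if $\nu(f)\geq1$ or $f$ has square type. If both hold, then $p^3\mid\Delta$.
\item[{\rm (b)}] If $\mu(f)\geq3$, or if $f$ and an integral neighbor both have square type, then $p^4\mid\Delta$.
\item[{\rm (c)}] We have $\mu(f)\ll(1+v(\Delta))q^{\lfloor\ell/2\rfloor}$.
\item[{\rm (d)}] The number $\mu(f)$ and the solubility of $f$ depend only on $f$ modulo $p^{v(\Delta)+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $p\mid\Delta$. Over an unramified extension, we then have $f=(a,b,c,pd,pe)$. By \eqref{res}, $p\mid\ind$ exactly when $p\mid e(b^2-4ac)$. Square type means $p\mid b^2-4ac$, and otherwise the multiple root of $\bar f$ is unique and rational. For $f=(a,b,c,pd,p^2e)$ we have $\Delta\equiv p^2c^2(b^2-4ac)(d^2-4ce)\pmod{p^3}$, which gives the second claim.

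(b) A path of length $2$ gives a model $(a,b,c,p^2d,p^4e)$. In the other case, $f=(a,b,c,pd,p^2e)$ with $b^2\equiv4ac$ and $d^2\equiv4ce$. If $p\mid c$, then $p$ divides $b$ and $d$. If not, a change of basis makes $p$ divide $b$ and $d$, and hence also $a$ and $e$. In every case \eqref{res} gives $p^4\mid\Delta$.

(c) The integral vertices lie within distance $v(\Delta)/2$ of the base, and the content of $f$ at each has valuation at most $\ell$. Off the at most four paths leading towards the roots, this valuation drops by $2$ at each step.

(d) This is as in \cite[\S5]{ST}. Integrality at distance $i\leq v(\Delta)/2$ depends on $f$ modulo $p^{2i}$. A square value of valuation at most $v(\Delta)$ remains a square. If instead $v(e)>v(\Delta)$, then $2v(d)\leq v(\Delta)$ because $\Delta\in(e,d^2)$, and Hensel's lemma gives a root.
\end{proof}

The function $W_p\cdot1_{\rm soluble}/\mu$ matches $W_p$. A form not of square type is soluble, by Hensel's lemma. Suppose $f$ has square type, $\bar f\neq0$ and $\nu(f)=0$. Then $f$ is soluble exactly when the constant is a square, since otherwise a solution would give an integral neighbor. So, by Lemma \ref{lem:quartic},
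\begin{equation}\label{dec1}
\frac{W_p\,1_{\rm soluble}}{\mu}=\mathbf1-\vartheta\nu-1_{\mathcal Q}+\nu\,1_{\mathcal Q}+\sum_{6\ell+m\geq4}\phi_{\ell,m}.
\end{equation}
For $\EE^\reg$, we take $\vartheta=1$ and let $\mathcal Q$ be the set of forms of square type. For $\EE$, we take $\vartheta=1/2$ and let $\mathcal Q$ be the subset where the constant is a nonsquare. The function $\phi_{\ell,m}$ is supported on type $(\ell,m)$, is $O(1+\nu)$, and is periodic modulo $p^{6\ell+m+1}$.

The functions $\nu$ and $1_{\mathcal Q}$ have level $1$ and conductor at most $q$. For $\nu$, this holds because it is a sum of characteristic functions of lattices whose duals consist of the forms $(a/p^2,b/p,c,d,e)$. The product $\nu1_{\mathcal Q}$ has level $2$ and conductor at most $q^2$.

\subsection{Weights on Lagrangians}

\begin{lemma}\label{lem:match}
For $\mathcal F=\EE^\reg$, the characteristic function of the primitive $w$ with $p\nmid\ind$ matches $W_p$.
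\end{lemma}

\begin{proof}
For such $w$, each $f_i(w)$ is soluble and has $\mu=1$, so the orbital integral is $1$. Conversely, take an orbit with soluble classes and $p\nmid\ind$, and choose $w$ in it with all $f_i(w)$ integral. The curve has connected special fiber and $q$ is odd, so the classes are unramified. Thus $w=gw_0$ over an unramified extension. The uniqueness of integral vertices makes $g$ integral, and so $w$ is integral and primitive.
\end{proof}

From now on $w$ is primitive. Put $j_i(u)=\dim(\bL\cap\Lambda_i(u))$. Let $\cR$ be the set where $j_i(u)\geq2$ for some $i$ and some $u\in\P^1(\overline\F_q)$. We use three observations.
\begin{itemize}
\item[(i)] If $j_i(u)=j$, then in a basis adapted to $u$, the last $j$ coefficients of $f_i$ are divisible by $p,\dots,p^j$. Indeed, $f_i$ is a determinant with $j$ columns in the ideal $(p,x)$.
\item[(ii)] If $j_i(u)\geq2$, then the other two quartics have square type. Indeed, either the reduction of such a quartic is zero, or the operator $\bar R$ in its chart \eqref{chart} preserves an isotropic plane.
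\item[(iii)] Outside $\cR$, the form $f_1$ is not of square type. If $\bar f_1=0$, then $\bL$ contains a nonzero vector $u\otimes y_u$ for every $u$. The $y_u$ are pairwise orthogonal, so all but at most four are isotropic. Two orthogonal isotropic vectors of $Q$ share a tensor factor, which puts $\bL$ in $\cR$. If $\bar f_1\neq0$, then $\bar R$ is cyclic. Were its characteristic polynomial a square $h^2$, the plane $h(\bar R)Q$ would be isotropic and invariant, which again puts $\bL$ in $\cR$.
\end{itemize}

For $u\in\P^1(\F_q)^3$, let $e_u$ be a lift of $u_1\otimes u_2\otimes u_3$ as a pure tensor. Define the Kneser neighbor
\[
L_u=\{x\in\O_p^8:\langle x,e_u\rangle\equiv0\bmod p\}+\O_p\,e_u/p,
\]
which is self-dual. Let $\cB_u$ be the set of $w$ for which $\Lambda$ contains some $x\equiv e_u\pmod p$ with $\langle x,e_u\rangle\equiv0\pmod{p^2}$. Complete $e_u$ to a symplectic basis with dual vector $e_u^*$. In this basis one checks the following. The valuation of $w$ in $\wedge^4L_u$ is $1$ on $\cB_u$, at most $0$ off $\cB_u$, and $-1$ if $e_u\notin\bL$. Membership in $\cB_u$ means that the reduction of $\Lambda$ in $L_u/pL_u$ does not contain $pe_u^*$, and on $\cB_u$ this reduction determines $\bL$. Finally, on $\cB_u$ each $f_i$ has an integral neighbor in the direction $u_i$.

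Let $r(0),\dots,r(4)$ be $0,0,1,1,q^2+1$. These values are chosen so that $r(j)$ is a linear combination of $1$, $q^j$ and $(-q)^j$; the coefficients are $O(q^{-2})$. Define
\[
\beta=\sum_u1_{\cB_u},\qquad r_i=\sum_{u\in\P^1(\F_q)}r(j_i(u)).
\]

\begin{proposition}\label{prop:dec}
For $\mathcal F=\EE^\reg$, the function $W_p$ is matched by a uniformly bounded function
\begin{equation}\label{dec2}
\mathbf1-\beta-r_1-r_2-r_3+\rho_2+\rho_3,
\end{equation}
whose terms are invariant under $G_2(\O_p)$ and $\O_p^\times$ and have the following properties.
\begin{itemize}
\item[{\rm (a)}] The functions $\beta$ and $r_i$ have level $1$.
\item[{\rm (b)}] The function $\rho_2$ has level $2$, depends only on $\bL$, and satisfies $\sum_{\bL}|\rho_2|^2\ll q^7$.
\item[{\rm (c)}] The function $\rho_3$ has level $3$, and $\rho_3=\sum_u1_{\cB_u}h_u(\bL)$ with $h_u\ll1$.
\item[{\rm (d)}] Every term is $O\bigl(\prod_i(1+\nu(f_i))\bigr)$.
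\end{itemize}
\end{proposition}

\begin{proof}
By (i) and Lemma \ref{lem:quartic}(a), we have $p\mid\ind$ on $\cR$ and on each $\cB_u$, which gives (a). Suppose $w\notin\cR$. By (iii), $\bar R$ is cyclic with at most one multiple eigenvalue $x$. Its eigenvector $y$ is isotropic, so $y=u_2\otimes u_3$, and $\det(R-x)$ is a unit times $((R-x)y,y)$ modulo $p^2$. Hence $\beta=\nu(f_1)\leq1$ outside $\cR$. The function of Lemma \ref{lem:match} is therefore $\mathbf1-\beta-1_\cR+\beta1_\cR$.

We move most of the last term to a neighboring vertex. Suppose $j_1(u_1)=2$, and write $\bL\cap\Lambda_1(u_1)=u_1\otimes P$. Choose a basis $u_1,u_1'$, and write $[y,z]$ for $u_1\otimes y+u_1'\otimes z$. Then $\Lambda$ has an integral basis
\[
[y_1,pz_1],\quad[y_2,pz_2],\quad[y_3,z_3],\quad[y_4,z_4],
\]
where $\bar y_1,\bar y_2$ span $P$ and $\bar z_3,\bar z_4$ span $P^\perp$. At the neighbor in the direction $u_1$, the vector $w$ becomes the primitive vector
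\[
w'=[y_1,z_1]\wedge[y_2,z_2]\wedge[py_3,z_3]\wedge[py_4,z_4].
\]
This step is reversible. We have $w\in\cB_u$ exactly when $\bL'$ contains a vector $[y,z]$ with $y=u_2\otimes u_3$ and $(y,z)=0$. This is a condition on $w'$ modulo $p$. When it holds, $\bL'$ meets the span of $u_1\otimes y$ and $u_1'\otimes y^\perp$ in dimension at least $3$. So $\bL'$ has $j_i\geq2$ somewhere for each $i$, and all three quartics of $w'$ have square type.

Let $\beta_1(w)$ count the $u$ with $w\in\cB_u$, $j_1(u_1)=2$, and $P$ not totally isotropic. There are at most two choices of $u_1$, and two of $y$ for each, so $\beta_1\leq4$. By the previous paragraph, $\beta_1$ has the same orbital integrals as a function $\beta_1'\leq4$ that depends only on $\bL$. Define $\beta_i$ and $\beta_i'$ similarly, and put
\[
\rho_2=\sum_ir_i-1_\cR+\sum_i\beta_i',\qquad\rho_3=\beta1_\cR-\sum_i\beta_i .
\]
Then \eqref{dec2} is bounded and matches $W_p$.

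On the support of $\rho_2$, either some $j_i(u)\geq3$, or two geometric pairs $(i,u)$ have $j_i(u)\geq2$. So $p^3\mid\Delta$, by (i), (ii) and Lemma \ref{lem:quartic}(a). The set $\cR$ has three irreducible components of dimension $8$. The points with $t_0=t_i=0$ in the proof of Theorem \ref{th:pairs} show that neither condition holds on a whole component. So the support has $O(q^7)$ points. Also $\rho_2\ll1$, except at the $O(q)$ points $\Lambda_i(u)$, where $\rho_2\ll q^2$. This proves (b).

For (c), let $w\in\cB_u$, and let $h_u$ be $1_\cR$ minus the contribution of $u$ to $\sum_i\beta_i$. If $w\in\cR$, then some $j_i(u_i)\geq2$. Indeed, suppose $\bL\supset u'\otimes P'$ for a plane $P'$ and some $u'\neq u_1$. Then $P'$ is orthogonal to $u_2\otimes u_3$, so it meets $u_2\otimes k^2$, and $j_2(u_2)\geq2$. It follows that $h_u=0$ unless some $j_i(u_i)\geq3$ or two of them equal $2$. In the first case $p^6\mid\Delta$, by (i). In the second, some $f_i$ and its neighbor both have square type, and $p^4\mid\Delta$ by Lemma \ref{lem:quartic}(b).

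Finally, $\beta\leq\prod_i\nu(f_i)$. If $\bL=\Lambda_1(u)$, then $p^2$ divides $f_2$ and $f_3$, so $\nu(f_2)=\nu(f_3)=q+1$. This gives (d).
\end{proof}

By (d) and Lemma \ref{lem:quartic}(c), each term $\phi_p$ of level $j\leq3$ in \eqref{dec1} or \eqref{dec2} satisfies
\begin{equation}\label{sizes}
O_{|\phi_p|}\ll(1+v(\Delta))^3q^{3\lfloor\ell/2\rfloor},\qquad\int|\phi_p|\ll q^{-j-1},\qquad\|\phi_p\|\ll q^{-4(j+1)/5}.
\end{equation}
The last two bounds follow from the first and \eqref{jac}. The first also holds for $\mathbf1$, and on $V$ it holds with $1$ in place of each $3$.

Multiplying out \eqref{dec2} over all $p$ gives test functions $\phi_{\mathfrak n}$. Here $\mathfrak n$ is a choice of a term other than $\mathbf1$ at finitely many primes. We put $|\mathfrak n|=\prod q^{j_p}$, where $j_p$ is the level of the term chosen at $p$.

\section{Fourier analysis on the Lagrangian Grassmannian}\label{sec:eis}

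In this section $k$ is $\Q$ or a function field, and $g\in G_2(\A)$ lies in a Siegel set with $y_1\geq y_2\geq y_3$. For a rational subspace $D$, let $H(D)$ be the adelic norm of $g^{-1}$ applied to a Pl\"ucker vector of $D$.

\subsection{Sums of heights}

Let $\Lambda_g$ be the Lagrangian spanned by the four shortest vectors $e_{ijl}$. It is $\Lambda_1(e_0)$ if $y_1\geq y_2y_3$, and otherwise it is spanned by $e_{000},e_{001},e_{010},e_{100}$ and has height $1/y$. Call $w$ {\it generic} if no $f_i(w)$ has a rational root.

\begin{lemma}\label{lem:heights}
{\rm (a)} We have $\sum_{\Lambda\neq\Lambda_g}H(\Lambda)^{-5-\epsilon}\ll y_1^8\,y^{1+O(\epsilon)}$.

{\rm (b)} The number of generic $\Lambda$ with $H(\Lambda)\leq T$ is $O((Ty)^\epsilon(T^5+T^4y))$.
\end{lemma}

\begin{proof}
Let $D\subset\Lambda_g$ have dimension $j\leq3$. The $\Lambda$ with $\Lambda\cap\Lambda_g=D$ form the big cell relative to $\Lambda_g/D$ in $D^\perp/D$. The space $\Lambda_g/D$ is spanned by vectors of norm $O(1)$. So its unipotent radical has a fundamental domain that changes heights by bounded factors, and the sum over the cell is bounded by a constant times its unipotent average. This average is the intertwining integral. Thus, for $s>5-j$,
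\[
\sum_{\Lambda\cap\Lambda_g=D}H(\Lambda)^{-s}\ll H(D)^{-s}\bigl(H(\Lambda_g)/H(D)\bigr)^{s-5+j}.
\]
The products of the $j$ smallest lengths of basis vectors are $d_1=y^{-1/2}$, $d_2=(y_1y_2)^{-1}$ and $d_3=y_1^{-1}y^{-1/2}$. We have $\sum_DH(D)^{-s}\ll d_j^{-s}$ for $s>4$, and $H(\Lambda_g)/d_3\ll y_1y^{-1/2}$. Take $s=5+\epsilon$. Up to $y^{O(\epsilon)}$, the four values of $j$ contribute at most $1$, $y^{5/2}$, $(y_1y_2)^5$ and $y_1^8y$. This proves (a).

A generic $\Lambda$ meets $\Lambda_1(e_0)$ trivially. So either $j=0$, or we are in the second case for $\Lambda_g$ and $D$ is a line with nonzero $e_{100}$-coordinate. By the same averaging argument, the sum of $H(D)^{-4-\epsilon}$ over these lines is $O(y^\epsilon/H(\Lambda_g))$. Take $s=5+\epsilon$ for $j=0$ and $s=4+\epsilon$ for $j=1$. This proves (b).
\end{proof}

\subsection{The functional equation}

For a quasi-character $\chi$ of $\cC$ with real part $\sigma$, put $\chi^*=|\cdot|^5\chi^{-1}$ and
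\[
F_\chi(w)=\int_{\A^\times}\phi_{\mathfrak n}(tw)\chi(t)\,d^\times t,\qquad
E(g,F_\chi)=\sum_{\Lambda}F_\chi(g^{-1}w_\Lambda).
\]
This is the Siegel Eisenstein series on $\Sp_8$, and $N(\phi_{\mathfrak n};g,\cdot)$ is its inverse Mellin transform. Only a fixed finite set of families $\chi_0|\cdot|^s$ occurs. Put $b(\chi)=L^S(\chi)L^S(\chi^2|\cdot|^{-2})L^S(\chi^2|\cdot|^{-4})$. We use the following known facts.
\begin{itemize}
\item[(E1)] The series converges for $\sigma>5$, continues meromorphically, and satisfies
\[
b(\chi)E(g,F_\chi)=b(\chi^*)E(g,\textstyle\bigotimes_vF_v^*).
\]
Here $F_v\mapsto F_v^*$ is a normalized intertwining operator, which for $v\notin S$ preserves the normalized spherical vector.
\item[(E2)] For a holomorphic section and $5/2\leq\sigma$, the function $bE$ has a pole at $|\cdot|^5$, which contributes $T^5\int\phi_{\mathfrak n}$ to $N$. Its other poles have $\chi^2=|\cdot|^{2\sigma}$ with $\sigma\in\{3,4\}$.
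\item[(E3)] Over $\Q$ these poles are simple. Away from their poles, $bE$ and $F_\infty^*$ decay rapidly in vertical strips.
\end{itemize}
See \cite{Ik,KR,GL} for number fields, and \cite{Hs} for all global fields and smooth test functions.

Put $z=\chi_p(p)$, so that $|z|=q^{-\sigma}$. Call a Lagrangian {\it special} if it has the form $\Lambda_i(u)$.

\begin{lemma}\label{lem:dual}
For each term other than $\mathbf1$ in \eqref{dec2}, there is a divisor $\pi_p(z)$ of $(1-z)(1-q^2z^2)(1-q^4z^2)$, with $\pi_p(0)=1$, such that $\pi_pF_p^*$ is holomorphic and has the following bounds on primitive vectors, up to a factor $O(q^{O(\epsilon)})$:
\[
\begin{array}{c|ccc}
&\mbox{\rm level }1&\mbox{\rm level }2&\mbox{\rm level }3\\\hline
\sigma=-\epsilon&q^7\ \ (q^8\mbox{ \rm if $\bL$ is special})&q^{31/2}&q^{24}\\
\sigma=2&q^3&q^{11/2}&q^{10}
\end{array}
\]
\end{lemma}

\begin{proof}
The functions on the $O(q^{10})$ Lagrangians of $\F_q^8$ decompose into five irreducible representations $I_0,\dots,I_4$ of $\Sp_8(\F_q)$. Put $j=\dim(\bL\cap\bL')$. By \cite{St}, the kernel $z^{4-j}$ acts on $I_i$ by
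\[
\alpha_i(z)=\prod_{m=0}^{i-1}(1-q^mz)\prod_{m=1}^{4-i}(1+q^mz).
\]
The space $I_0$ consists of the constants, and $I_0+I_1$ is spanned by the functions $1_{x\in\bL}$. For fixed $\bL'$, we thus have $q^j\in I_0+I_1$. The formula for $\alpha_4$ gives $(-q)^j\in I_4$.

Let $F^0$ be the spherical vector. Then $z^{2-j}F^0$ is the spherical vector of the lattice $\{x:\bar x\in\bL'\}$, which is self-dual up to a scalar. So the intertwining operator acts on $I_iF^0$ by $\eta_i=(z/z^*)^2\alpha_i(z^*)/\alpha_i(z)$, where $z^*=q^{-5}/z$. After cancellation,
\[
\eta_i=(q^5z^2)^{n_i}\,\varpi_i(z^*)/\varpi_i(z),\qquad(n_0,\dots,n_4)=(0,1,2,2,1),
\]
where $\varpi_0=1$ and
\begin{align*}
\varpi_1&=(1-z)(1+qz),&\varpi_2&=(1-z)(1-q^2z^2)(1+q^2z),\\
\varpi_4&=(1-z)(1-qz),&\varpi_3&=(1-z)(1-q^2z^2)(1-q^2z).
\end{align*}
We compute the first row of the table at $\sigma=0$; moving to $-\epsilon$ costs $q^{O(\epsilon)}$.

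For $r_i$, take $\pi_p=(1-z)(1-q^2z^2)$. Only $I_0$, $I_1$ and $I_4$ occur, and on these $\pi_p\eta$ is $O(q^6)$ at $\sigma=0$ and $O(q)$ at $\sigma=2$. The components of $r_i$ are $O(\sum_uq^{j_i(u)-2})$. Since $\sum_uj_i(u)\leq4$ unless $\bar f_i=0$, and $j_i(u)+j_i(u')\leq4$ always, this is $O(q^2)$, and it is $O(q)$ unless $\bL$ is special.

The section attached to $1_{\cB_u}h_u$ is $z\,h\,F^0_u$. Here $F_u^0$ is the spherical vector of $L_u$, and $h$ is a bounded function on the Lagrangians of $L_u/pL_u$. Its transform is $z\sum_i\eta_ih_iF_u^{0*}$, where $h_i$ is the component of $h$ in $I_i$. The size of $zF_u^{0*}$ is $q^{5-2\sigma}$ on $\cB_u$, at most $q^{-\sigma}$ off $\cB_u$, and $q^{-5}$ if $e_u\notin\bL$. The number of $u$ with $e_u\in\bL$ is $O(q^2)$. It is $O(q)$ unless $\bL$ is special, since the only surfaces in the Segre threefold that lie in a $\P^3$ are the fibers of its three projections.

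For $\beta$, take $\pi_p=\varpi_1$. We have $h=1-1_{pe_u^*\in\Lambda}$, so only $h_0$ and $h_1$ occur. Both are bounded, and $h_1\ll q^{-4}$ on $\cB_u$. Hence each $u$ with $e_u\in\bL$ contributes $O(q^6)$ at $\sigma=0$ and $O(q)$ at $\sigma=2$. Each other $u$ contributes $O(1)$.

For $\rho_2$ and $\rho_3$, let $\pi_p$ be the full product. Then $\pi_p\eta_i$ is $O(q^{12})$ at $\sigma=0$ and $O(q^2)$ at $\sigma=2$. Each component of a function is bounded pointwise by the $\ell^2$-norm of that function. This norm is $O(q^{7/2})$ for $\rho_2$, and $O(q^5)$ for each $h$ in $\rho_3$. For $\rho_3$, the sum of $|zF_u^{0*}|$ over $u$ gives a further factor $q^{7-2\sigma}$.
\end{proof}

Put $e_{\mathfrak n}(g,\lambda')=N(\phi_{\mathfrak n};g,\lambda')-|\lambda'|^5\int\phi_{\mathfrak n}$.

\begin{proposition}\label{prop:eis}
For $|\mathfrak n|\leq T$ there are functions $a_{\mathfrak n}(g,\lambda')$ such that
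\begin{equation}\label{conv}
|e_{\mathfrak n}(g,\lambda')|\leq\int|a_{\mathfrak n}(g,\lambda'/t)|\,d\theta(t),\qquad
|a_{\mathfrak n}(g,\lambda')|\leq\int|e'_{\mathfrak n}(g,\lambda'/t)|\,d\theta(t).
\end{equation}
Here $e'_{\mathfrak n}$ is formed like $e_{\mathfrak n}$, with another fixed test function at $S$. The positive measure $\theta$ on $\cC$ is independent of $\mathfrak n$, is supported on $|t|\geq1$, and satisfies $\int|t|^{-4-\epsilon}d\theta\ll T^\epsilon$. For $1\leq|\lambda'|\leq T$ and $y_1\leq T$, we have
\begin{equation}\label{abound}
\sum_{|\mathfrak n|\asymp M}|a_{\mathfrak n}(g,\lambda')|\ll T^\epsilon\bigl(M^{25/3}y_1^8y+|\lambda'|^2M^4(y_1^6+y^3)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\Pi(s)$, with zeros only in $\sigma\leq4$, as follows. It cancels the poles at $\sigma=3,4$ in (E2), the reflections under $\chi\mapsto\chi^*$ of all the poles in (E2), and the poles of the $F_v^*$ with $v\in S$ in $-1\leq\sigma\leq5/2$.

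Over $\Q$, we take a fixed product of factors $s-s_0$ and $1-cp^{-s}$. Over a function field with $q_0$ constants, we take a product of factors $1-cq_0^{-s}$ from a fixed finite list. We need only $o(\log T)$ of them. Indeed, after multiplication by the eigenvalues $\alpha_i(z)$ at the primes of $\mathfrak n$, our sections are combinations of translates of sections that are spherical outside $S$. So the order of a pole is $O(1)$ for each such prime.

Let $\Theta=\Pi\,b\prod_p\pi_p$. By (E1), (E2) and Lemma \ref{lem:dual}, the function $\Theta E$ is holomorphic for $\sigma\geq-1$, except at $|\cdot|^5$. Define $a_{\mathfrak n}$ to be its inverse Mellin transform along any line $-1\leq\sigma<5$. Apart from the polynomial factor of $\Pi$, the function $\Theta$ is a Dirichlet series that converges absolutely for $\sigma>4$. The polynomial factor only differentiates the test function at infinity. Likewise $1/\Theta$ is, for $\sigma>4$, the Mellin transform of a measure supported on $|t|\geq1$. Take absolute values of the coefficients, and include majorants of the factors $\pi_p^{\pm1}$ at all primes. The product converges for $\sigma>4$, and this gives $\theta$ and \eqref{conv}.

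For \eqref{abound}, take $\sigma=-\epsilon$, apply (E1), and expand the Eisenstein series on the right. For the special $\Lambda$ and for $\Lambda_g$, move the individual terms back to $\sigma=2$. No pole is crossed, because $b(\chi^*)$ converges absolutely for $\sigma<5/2$. These $\Lambda$ satisfy $\sum H(\Lambda)^{-3}\ll y_1^6+y^3$. The second row of Lemma \ref{lem:dual}, summed over $\mathfrak n$, is $O(M^{4+\epsilon})$. This gives the second term of \eqref{abound}.

For any other $\Lambda$, the product of the primes at which $\bL$ is special has norm $(TH(\Lambda))^{O(1)}$. On average over $\mathfrak n$, these primes therefore cost only a divisor function. So the first row of Lemma \ref{lem:dual} sums to $M^{25/3}$, up to an arbitrarily small power of $TH(\Lambda)$. Lemma \ref{lem:heights}(a) now gives the first term.
\end{proof}

\section{Uniformity estimates}\label{sec:unif}

Sums over curves in this section run over the $(A,B)\in\O_S^2$ for which $(\lambda^{-2}A,\lambda^{-3}B)$ lies in a fixed compact subset of $\prod_{v\in S}(k_v^2\setminus\{\Delta=0\})$. Let $h(E)$ be the number of classes in $H^1(k,E[2])$ that are unramified outside $S$ and the primes dividing $\Delta$. Put $u(E)=\prod_pq^{\lfloor\ell_p/2\rfloor}$.

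If $x^3+Ax+B$ defines a field $K$, then Kummer theory gives $h(E)\ll T^\epsilon|\Cl(K)[2]|$. There are $O(T^3)$ other curves, and they have $h(E)\ll T^\epsilon$ by genus theory. So curves with rational $2$-torsion are always negligible.

\begin{proposition}\label{prop:tail}
Let $k$ be any global field of characteristic not $2$ or $3$.
\begin{itemize}
\item[{\rm (a)}] We have $\sum_{\ind\geq J}u(E)^3h(E)\ll T^\epsilon(T^5/J+T^4)$.
\item[{\rm (b)}] Fix finitely many primes, and a type $(\ell,m)$ at each. The sum of $h(E)$ over the curves with $\ind\leq T^{3/5}$ that have these types, and whose index is divisible by these primes, is $O(T^{5+\epsilon}\prod q^{-5\ell-m})$.
\end{itemize}
\end{proposition}

\begin{proof}
The classes that are locally trivial at $S$ and at the primes dividing $\Delta$ form a subgroup of index $O(T^\epsilon)$. They are Selmer classes, and at those places their forms are equivalent to $\kappa_{AB}$. So we may bound the sum of $h(E)$ by Proposition \ref{prop:trace}, using any $\phi\geq0$ with $O_{\phi_v}(\kappa_{AB})\geq1$ for the curves in question.

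(b) At $p$, the form $\kappa_{AB}$ is equivalent to an element of $p^\ell L$, where $L$ is the lattice of forms for which $(v(c),v(d),v(e))$ is at least
\[
(0,\lceil m/2\rceil,m),\qquad\mbox{or}\qquad(1,1,1),\ (1,1,2),\ (1,2,2).
\]
The last three cases are for a triple root of the reduction, with $m=2,3,4$. Let $\phi_p$ be the sum of the characteristic functions of the distinct $G_1(\O_p)$-translates of $p^\ell L$. There are $O(q^{\lceil m/2\rceil})$ of them in the first case and $O(q)$ in the others, so $\int\phi_p\ll q^{-5\ell-m}$. The discriminant has degree at most $4$ in each coefficient, and it takes the valuation $6\ell+m$ on $p^\ell L$. Hence $\|\phi_p\|\ll q^{-5\ell-m+(6\ell+m)/5}$.

Evaluating the invariants on the dual lattice bounds the conductor by $q^\ell$ times $\max(q,q^{m/2})$, $q$, $q$ and $q^{4/3}$ in the four cases. Meanwhile $v(\ind)-3\ell$ equals $\lfloor m/2\rfloor$, $0$, $1$ and $1$. Since $p\mid\ind$, the total conductor is at most $\ind^{3/2}\leq T^{9/10}$, and $\prod q^{(6\ell+m)/5}\leq\ind^{4/5}\leq T^{1/2}$. By Lemma \ref{lem:D} and \eqref{jac}, all three terms in Proposition \ref{prop:trace} satisfy the stated bound.

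(a) First consider the curves with $\ell=0$ at every prime. For a given index ideal $\mathfrak a$ of norm at most $T^{1-\epsilon}$, use the lattices with exponents $(0,j,2j)$, where $j=v(\mathfrak a)$. The conductor is $N\mathfrak a$, and the argument above gives $O(T^{5+\epsilon}/N\mathfrak a^2)$.

For larger index we fiber over fields, as in \cite[\S7]{ST}. The cubic field $K$ has discriminant of norm $D\ll T^{4+2\epsilon}$. A root of $x^3+Ax+B$ is a primitive vector of height $O(T)$ in the lattice of $S$-integers of $K$ of trace zero. This lattice has rank $2$ and covolume $\asymp D^{1/2}$, so it has $O(1+T^2D^{-1/2})$ lines of such height. Each line gives $O(1)$ curves. Moreover, the sum of $|\Cl(K)[2]|$ over the fields of discriminant at most $D$ is $O(D^{1+\epsilon})$. For non-Galois fields this is the class group theorem of \cite{BSW1}. For cyclic fields it holds because there are $O(D^{1/2+\epsilon})$ of them, each with class number $O(D^{1/2+\epsilon})$. So the large indices contribute $O(T^{4+O(\epsilon)})$.

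In general, twist by a generator of $\prod p^{\ell}$, of norm $L$ say. This replaces $T$ by $T/L$ and $J$ by $J/L^3$. Since $\sum_{L\ll T}u^3L^{-2}\ll T^\epsilon$, the result follows.
\end{proof}

For the rest of the paper, put $\delta=1/1000$. Under \eqref{hyp} we have $h(E)\ll T^{\delta/2+\epsilon}$.

\begin{corollary}\label{cor:tail}
Assume \eqref{hyp}, and let $T'=|\lambda'|\leq T$. Then
\[
\sum_{|\mathfrak n|\asymp M}\int_{\max y_i\asymp Y}N(|\phi_{\mathfrak n}|;g,\lambda')\,dg\ll T^{\delta/2+\epsilon}\Bigl(\frac{T'^{\,5+6\delta}}{MY}+T'^{\,9/2-\delta}+T'^{\,4}Y\Bigr).
\]
The last term bounds the nongeneric $w$, and the first two bound the generic $w$.
\end{corollary}

\begin{proof}
Each curve has at most $h(E)^2$ relevant orbits, and is counted for $O(T^\epsilon)$ values of $\mathfrak n$. By \eqref{sizes}, each orbit has weight $O(T^\epsilon u(E)^3)$.

Suppose $f_i(w)$ has a rational root $x$. In local bases adapted to $g_i^{-1}x$, the form $g_i^{-1}f_i(w)/\lambda'$ is $(0,b,c,d,e)$, where the idele $b$ has norm $\|g_i^{-1}x\|^{-2}/T'$. At $S$ we have $|b|_v\asymp1$, and outside $S$ we have $b\mid\ind$ by \eqref{res}. Hence
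\begin{equation}\label{root}
\ind\gg T'\,\|g_i^{-1}x\|^2\gg T'/y_i.
\end{equation}
Proposition \ref{prop:tail}(a) gives the last term.

For generic $w$, also fix the ideal $\mathfrak u=\prod p^{\lfloor\ell/2\rfloor}$. Let $M'\gg M$ be the product of $q^{6i-1}$ over $p^i\parallel\mathfrak u$ and of $q^{j_p}$ over the other primes of $\mathfrak n$. The conditions $\mathfrak u^4\mid A$, $\mathfrak u^6\mid B$ and $p^{j_p+1}\mid\Delta$ are defined modulo an ideal $\mathfrak m$ with $N\mathfrak m\leq M'^2$. Their density times $u^4$, summed over a dyadic range of $M'$, is $O(T^\epsilon/M')$. If $M'>T'^{1/2+\delta}$, both parts of Proposition \ref{prop:tail} together give the second term.

Otherwise, suppose that $y_1\asymp Y$. Fix $f_1$ and integrate over the other two factors of $G_2$. This costs $O(T^\epsilon h(E)u^3)$. It remains to count the forms $f_1$ with $a\neq0$ that satisfy our conditions; let $\psi$ be the test function that detects them. The ranges of $c,d,e$ have size $\gg T'$, so the sum over these coefficients is at most $O((1+N\mathfrak m/T')^3)=O(T'^{\,6\delta})$ times an integral. The unipotent average turns the sum over $b$ into an integral. Finally, scaling invariance gives $P(a)\ll T^\epsilon N(\gcd(a,\mathfrak m))\int\psi$, and this gcd has mean $O(T^\epsilon)$ over $a\neq0$. The count is therefore $O(T^\epsilon T'^{\,5+6\delta}Y^{-1}\int\psi)$. By Lemma \ref{lem:quartic}(c), $\int\psi$ is at most $T^\epsilon u$ times the density of the conditions. This gives the first term.
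\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

From now on $\lambda=\tau^2$.

\subsection{The first moment}

Multiply out \eqref{dec1} over all $p$, and call the resulting test functions $\psi_{\mathfrak n}$. Unfolding gives
\[
M_1(\mathcal F,\tau)=\sum_{\mathfrak n}\int_{[G_1]}N(\psi_{\mathfrak n};g,\lambda)\,dg+O(T^{3+\epsilon}).
\]
Attach a pair $(s,\gamma)$ to each term of \eqref{dec1}: take $(1,1)$ at level $1$, $(2,2)$ at level $2$, and
\[
(5\ell+m-1-\lfloor\ell/2\rfloor,\ 6\ell+m+1)\quad\mbox{for }\phi_{\ell,m}.
\]
The term has conductor at most $q^\gamma$ and $L^1$-norm $O(\gamma q^{-s-1})$, and in every case $s\geq4\gamma/7$.

Consider the $\mathfrak n$ with $\prod q^\gamma>T^{1-\epsilon}$. Each orbit has weight $O(T^\epsilon u(E))$. The curves with $\ind>T^{3/5}$ contribute $O(T^{22/5+\epsilon})$, by Proposition \ref{prop:tail}(a). For the others, apply part (b) and sum over the types at the primes of $\mathfrak n$ and of $u(E)$. This gives $O(T^{5-4/7+\epsilon})$.

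To the remaining $\mathfrak n$ we apply Proposition \ref{prop:trace}, and then extend its three terms to all $\mathfrak n$. For the first two, this costs $O(T^{5-4/7+\epsilon})$, and the completed sums are $2\V T^5$ and $\V T^5$. For the third, each prime contributes $O(\gamma q^{-1-\gamma/14})$ to the bound for $\cS(\psi_{\mathfrak n})$ from Lemma \ref{lem:D}. So
\[
C(\mathcal F,W):=\sum_{\mathfrak n}\cS(\psi_{\mathfrak n})
\]
converges absolutely, and the extension costs $O(T^{9/2-1/14+\epsilon})$. Since $T^{31/7}=X^{3/4-1/84}$, this proves the asymptotic formula in Theorem \ref{T2}.

\subsection{The second moment}

Let $k$ be as in Theorem \ref{T1}. By Theorem \ref{th:pairs}, a generic orbit with locally soluble classes is an ordered pair of independent Selmer elements. A curve has $(|\Sel_2|-1)(|\Sel_2|-2)$ such pairs. So Proposition \ref{prop:dec} gives
\begin{equation}\label{start}
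M_2-3M_1+2M_0=\int_{[G_2]}\ \sum_{w\text{ generic}}\ \sum_{\mathfrak n}\phi_{\mathfrak n}(g^{-1}w/\lambda)\,dg+O(T^{3+\epsilon}).
\end{equation}
We call an error {\it acceptable} if it is $O(T^{9/2-\delta/2+\epsilon})$. The six orderings of the $y_i$ are treated alike, so we describe the case $y_1\geq y_2\geq y_3$.

\medskip\noindent{\bf Step 1: Truncation.}
There are no generic $w$ unless $y_1\ll T^{1/2}$. The sum over $\mathfrak n$ is $O(T^\epsilon)$, since \eqref{dec2} is bounded and equals $1$ when $p\nmid\Delta$. Each $\Lambda$ carries $O(1)$ relevant vectors $w$. By Lemma \ref{lem:heights}(b), the region $y>T^{1/2+\delta}$ is therefore acceptable. Next, split into dyadic ranges $|\mathfrak n|\asymp M$ and $y_1\asymp Y$. By Corollary \ref{cor:tail}, we may restrict to
\begin{equation}\label{range}
MY\leq T^{1/2+7\delta},\qquad y\leq T^{1/2+\delta}.
\end{equation}

\medskip\noindent{\bf Step 2: Adding nongeneric vectors.}
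Where $y_1\leq T^{2/5}$, extend the sum to all $w$. Where $y_1>T^{2/5}$, extend it to all $w$ with $a\neq0$. In the second region $y_2,y_3\ll T^{1/10+\delta}$, and any rational root $x$ of $f_1$ is not $e_0$, so $\|g_1^{-1}x\|\gg1$. By \eqref{root}, every added vector has $\ind\gg T^{3/5}$. By Proposition \ref{prop:tail}(a), these vectors contribute $O(T^{22/5+\delta/2+\epsilon})$.

\medskip\noindent{\bf Step 3: The main body.}
Let $y_1\leq T^{2/5}$. We show that $N(\phi_{\mathfrak n};g,\lambda)$ may be replaced by $T^5\int\phi_{\mathfrak n}$. Fix $M$ and $Y$. For a family of functions $x_{\mathfrak n}(g,\lambda')$, write
\[
[x](\lambda')=|\lambda'|^{-4-\epsilon}\sum_{|\mathfrak n|\asymp M}\int|x_{\mathfrak n}(g,\lambda')|\,dg,
\]
where the integral is over the part of \eqref{range} with $y_1\asymp Y$. Put $T_1=T^{1/2-7\delta}MY\leq T$.

For $|\lambda'|\leq T_1$, Corollary \ref{cor:tail} and \eqref{sizes} give $[e'](\lambda')\ll T^{1/2-\delta/2+\epsilon}$; note that no vector is counted when $|\lambda'|$ is small. Since $\theta$ is supported on $|t|\geq1$, the second inequality in \eqref{conv} gives the same bound for $[a](\lambda')$.

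For $T_1\leq|\lambda'|\leq T$, integrate \eqref{abound}. A dyadic box in the $y_i$ has measure $O(1/y)$, and $y^2\ll Y^4y^{2/3}$. So
\[
[a](\lambda')\ll T^\epsilon\Bigl(\frac{M^{25/3}Y^8}{T_1^4}+\frac{(MY)^4\,T^{2/5}}{T_1^2}\Bigr)\ll T^{1/6+59\delta}+T^{2/5+29\delta}.
\]
This is smaller than the previous bound. The first inequality in \eqref{conv} now gives $[e](\lambda)\ll T^{1/2-\delta/2+\epsilon}$, so the error is acceptable.

\medskip\noindent{\bf Step 4: The cusp.}
Let $y_1>T^{2/5}$. For each $a\neq0$, apply Poisson summation to the variable $R$ in \eqref{chart}. Translations in $R$ come from the unipotent radical attached to $\Lambda_1(e_0)$, and conjugation by $g^{-1}$ contracts this group by a factor $\gg y_1/(y_2y_3)\gg T^{3/10-\delta}$. The period of $\phi_{\mathfrak n}$ has norm $O(M^2)=O(T^{1/5+14\delta})$. So the nonzero frequencies are negligible. The zero frequency, summed over $a$, is
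\[
T^5\Bigl(\int\phi_{\mathfrak n}+D_{\phi_{\mathfrak n}}(t^2/\lambda)\Bigr),
\]
where $t$ is the Iwasawa coordinate of the first factor.

\medskip\noindent{\bf Step 5: Completing the main terms.}
By \eqref{sizes} and Lemma \ref{lem:D},
\[
\sum_{|\mathfrak n|\asymp M}\Bigl|\int\phi_{\mathfrak n}\Bigr|\ll M^{-1+\epsilon},\qquad
\sum_{|\mathfrak n|\asymp M}|D_{\phi_{\mathfrak n}}(t^2/\lambda)|\ll M^{-1/2}\min\bigl(1,(|t|^2/T)^{3/5}\bigr).
\]
The first bound lets us drop the conditions \eqref{range} from the terms $T^5\int\phi_{\mathfrak n}$. These terms then sum to $8\V T^5$.

The second bound lets us drop the same conditions from the terms containing $D$. The set $y>T^{1/2+\delta}$ has measure $O(T^{-1/2-\delta+\epsilon})$. If $MY>T^{1/2+7\delta}$, then $M>T^{3\delta}$ or $Y>T^{1/2+4\delta}$, and both cases are acceptable. Extending the integral over $t$ to $|t|\leq T^{2/5}$ costs $O(T^{9/2-1/50})$. The other two factors of $[G_2]$ have total volume $4$. So the first cusp contributes $4T^{9/2}\sum_{\mathfrak n}\cS(\phi_{\mathfrak n})$.

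We show in the next subsection that this sum is $C=C(\EE^\reg,W)$, and the same holds at the other two cusps. Hence, with acceptable error,
\[
M_2-3M_1+2M_0=8\,\V T^5+12\,C\,T^{9/2}.
\]
M\"obius inversion, Poisson summation in $(A,B)$ and Proposition \ref{prop:tail}(a) give $M_0=\V T^5+O(T^{4+\epsilon})$. Combining this with the formula for $M_1$ gives $M_2=15\,\V T^5+15\,C\,T^{9/2}+O(T^{9/2-\delta/2+\epsilon})$, which is Theorem \ref{T1}.

\subsection{Computing the secondary term}

Let $\mathcal F=\EE^\reg$. Fourier analysis on the compact group $\cC/\cC^2$ gives
\[
\cS(\phi)=c_k\sum_{\chi^2=1}Z(\chi|\cdot|^{1/2})
\]
for a constant $c_k>0$, where $Z$ is the Tate integral from Lemma \ref{lem:D}. All terms of \eqref{dec1} and \eqref{dec2} are now invariant under $\O_p^\times$, so only the characters unramified outside $S$ occur. Summing over $\mathfrak n$, for either representation, gives
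\begin{equation}\label{const}
c_k\sum_{\chi}L^S(\tfrac12,\chi)\prod_{v\in S}Z_v(\chi)\prod_{p\notin S}\frac{Z_p(\chi)}{L_p(\frac12,\chi)}.
\end{equation}
The product converges absolutely, by \eqref{sizes}. Up to the normalization of $d^\times a$, the factor $Z_v(\chi)$ is $\int\phi_v\,\chi_v(a)|a|^{-1/2}$, where $\phi_v$ is the full function matching $W_v$.

By averaging over the maximal compact subgroup, we may replace $\chi_v(a)|a|^{-1/2}$ by
\[
\int_{\P^1(k_v)}\chi_v(f(u))\,|f(u)|^{-1/2}\,du,
\]
which is invariant under $\PGL_2(k_v)$. By \eqref{jac}, $Z_v(\chi)$ therefore depends only on the orbital integrals of $\phi_v$. Passing from $V$ to $\X$ multiplies it by the ratio of the two constants $c_v$, and by $|E(k_v)/2E(k_v)|/|E(k_v)[2]|=|2|_v^{-1}$. These factors have product $1$. So \eqref{const} is the same for both representations, as claimed in Step 5.

It remains to prove the last assertion of Theorem \ref{T2}. Start from any admissible set $S_0$, with nonzero weights $W_v\geq0$. Form $S$ by adding primes, so that each nontrivial quadratic character unramified outside $S_0$ is nontrivial at one of them. At each added prime, take a nonzero weight $W_v^0\geq0$ supported on irreducible cubics. Then $H^1(k_v,E[2])=0$, so there is only one orbit. If $\phi_v^0$ matches $W_v^0$, then
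\[
\phi_v(f)=\sum_{d}|d|^{-9/2}\phi_v^0(f/d),
\]
with $d$ running over representatives of $k_v^\times/k_v^{\times2}$, matches another weight $W_v\geq0$. For this weight, $Z_v(\chi)=0$ unless $\chi_v$ is trivial. So only $\chi=1$ survives in \eqref{const}, and all of its local factors are positive. Thus $C(\EE^\reg,W)$ is a positive multiple of $\zeta_k(1/2)$. This completes the proofs of Theorems \ref{T1} and \ref{T2}. $\Box$

\end{document}
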